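\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage{times}
\usepackage[margin=1.15in]{geometry}

\newcommand{\Sig}[1]{\mathbf{\Sigma}^0_{#1}}
\newcommand{\Pii}[1]{\mathbf{\Pi}^0_{#1}}
\newcommand{\Del}[1]{\mathbf{\Delta}^0_{#1}}
\newcommand{\Rect}{(\Sig{\xi}\times\Sig{\xi})_\sigma}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}
\newenvironment{pf}[1][Proof]{\noindent\textbf{#1.} }{\hfill$\square$\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}

\title{Baire-class $\xi$ colorings: a short proof for all levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\renewcommand{\thefootnote}{}
\footnotetext{\emph{2020 Mathematics Subject Classification.} Primary: 03E15, Secondary: 54H05}
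\footnotetext{\emph{Keywords and phrases.} Baire category, Borel class, coloring, dichotomy, rectangle, $\sigma$-filter}}

\noindent\textbf{Abstract.} Lecomte and Zelen\'y proved that, for $\xi\leq 3$, there is a least analytic relation without $\Sig{\xi}$-measurable countable coloring, with respect to continuous homomorphisms. We give a short classical proof, based on Baire's theorem and on countably complete filters. It does not depend on the level, and so establishes their conjecture that this holds for each $1\leq\xi<\omega_1$. The same argument proves their second conjecture, on separation by countable unions of $\Sig{\xi}$ rectangles.

\section{Introduction}

Our descriptive set theoretic notation is that of [K]. We write $\Delta(X)$ for the diagonal of $X^2$.

\begin{defi}
Let $A\subseteq X^2$ and $B\subseteq Y^2$ be relations.\smallskip

\noindent (1) A set $D\subseteq X$ is \emph{$A$-discrete} if $A\cap D^2=\emptyset$. A \emph{countable coloring} of $(X,A)$ is a map from $X$ into $\omega$ with $A$-discrete fibers.\smallskip

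\noindent (2) A \emph{homomorphism} from $(X,A)$ into $(Y,B)$ is a map $f:X\to Y$ with $(f\times f)[A]\subseteq B$.
\end{defi}

Kechris, Solecki and Todor\v cevi\'c [K-S-T] found a Borel relation $\mathbb{G}_0$ on $2^\omega$ with the following property: an analytic relation on a Polish space has no Borel countable coloring if and only if it receives a continuous homomorphism from $\mathbb{G}_0$. Lecomte and Zelen\'y asked for a similar test at each level of the Borel hierarchy. Their main result is Theorem 5.1 in [L-Z1].

\begin{thm}[Lecomte, Zelen\'y]\label{LZ}
There is an analytic relation $\BA_3$ on a $0$-dimensional Polish space $\XX_3$ such that each analytic relation $A$ on a Polish space $X$ satisfies exactly one of the following:\smallskip

\noindent (a) $(X,A)$ has a $\Del{3}$-measurable countable coloring,\smallskip

\noindent (b) there is a continuous homomorphism from $(\XX_3,\BA_3)$ into $(X,A)$.
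\end{thm}

The work closest to ours is the following.\medskip

\noindent - The proof in [L-Z1] combines the Gandy-Harrington topology, Louveau's separation theorem [Lo], and a detailed study of certain finite binary sequences. That paper also treats the levels one and two. Examples without $\Del{\xi}$-measurable countable coloring are built for all $\xi$ in [L-Z2].\medskip

\noindent - Carroy, Miller and Soukup [C-M-S] derive the results at level two from the open dihypergraph dichotomy.\medskip

\noindent - Greenberg, Lecomte, Turetsky and Zelen\'y [G-L-T-Z] give a new proof of Theorem \ref{LZ}, using forcing and true stage relations. For general $\xi$ they obtain a weak dichotomy, in which the homomorphism need not be continuous. A further proof of Theorem \ref{LZ}, through the Debs-Saint Raymond representation of Borel sets, is announced in [L].\medskip

Our proof needs no effective descriptive set theory, separation theorem, true stages or representation theorem. Nothing in it is specific to the level three, so we prove the following statement. It contains Theorem \ref{LZ} and Conjecture 1 in [L-Z1]. As far as we know, it is new for $\xi\geq 4$.

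\begin{thm}\label{main}
Let $1\leq\xi<\omega_1$. There is an analytic relation $\BA_\xi$ on a $0$-dimensional Polish space $\XX_\xi$ such that each analytic relation $A$ on a Polish space $X$ ($0$-dimensional if $\xi=1$) satisfies exactly one of the following:\smallskip

\noindent (a) $(X,A)$ has a $\Del{\xi}$-measurable countable coloring,\smallskip

\noindent (b) there is a continuous homomorphism from $(\XX_\xi,\BA_\xi)$ into $(X,A)$.
\end{thm}

A small change gives Conjecture 2 in [L-Z1], which is proved there for $\xi\leq 2$. We denote by $\Rect$ the class of countable unions of products of two $\Sig{\xi}$ sets.

\begin{thm}\label{rect}
Let $1\leq\xi<\omega_1$. There are $0$-dimensional Polish spaces $\XX^0,\XX^1$ and disjoint analytic sets $\BA^0,\BA^1\subseteq\XX^0\times\XX^1$ such that any two disjoint analytic subsets $A_0,A_1$ of a product $X_0\times X_1$ of Polish spaces satisfy exactly one of the following:\smallskip

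\noindent (a) some $\Rect$ set contains $A_0$ and is disjoint from $A_1$,\smallskip

\noindent (b) there are continuous maps $f_i:\XX^i\to X_i$ with $(f_0\times f_1)[\BA^t]\subseteq A_t$ for each $t\in 2$.
\end{thm}

The simplification has two sources. First, the example is generated freely by three rules. Each finite approximation is linked to at most one other, so the homomorphism can be built one link at a time. Second, we attach to the approximations $\sigma$-filters rather than $\Sigma^1_1$ sets. The $\Pii{\eta}$ members of a $\sigma$-filter do the work of the closure of a $\Sigma^1_1$ set in Louveau's topology $T_\eta$, and no definability has to be checked.

Several ideas come from earlier work. Lemma \ref{untag} is an untagging lemma in the sense of Steel [S]. Such lemmas are used to rule out colorings in [G-L-T-Z], where they are related to a Baire category theorem of M\'atrai. Resuming an interrupted approximation, as in our rule (R), is already central in [L-Z1]. The decrease of ordinals in that rule is modeled on the back-and-forth relations of Ash's systems [A]. The use of $\sigma$-ideals in place of effective methods is in the spirit of Miller's classical proofs [M]. No result from these papers is used below.

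\section{Some general facts}

We use Baire's theorem, the Baire property of Borel sets, and the fact that nonempty analytic sets are continuous images of $\omega^\omega$. We also use the generalized reduction property (22.16 in [K]): if $X$ is Polish, and $0$-dimensional when $\xi=1$, then any sequence $(D_n)$ of $\Sig{\xi}$ subsets of $X$ can be shrunk to a sequence of pairwise disjoint $\Sig{\xi}$ sets $D'_n\subseteq D_n$ with the same union. Thus (a) in Theorem \ref{main} is equivalent to
\begin{equation}\tag{$*$}
X\text{ is a countable union of $A$-discrete $\Sig{\xi}$ sets.}
\end{equation}

\begin{defi}
A \emph{$\sigma$-filter} on a set $W$ is a nonempty family of nonempty subsets of $W$ which is closed under supersets and countable intersections.
\end{defi}

\begin{lem}\label{filter}
Let $\F$ be a $\sigma$-filter on $W$.\smallskip

\noindent (a) Let $\B$ be a nonempty family of subsets of $W$, closed under countable intersections, such that $W\setminus B\notin\F$ for each $B\in\B$. Then some $\sigma$-filter contains $\F\cup\B$.\smallskip

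\noindent (b) If $W=\bigcup_{n\in\omega}W_n$, then some $\sigma$-filter contains $\F$ and one of the $W_n$'s.
\end{lem}

\begin{pf}
(a) The sets $F\cap B$ with $F\in\F$ and $B\in\B$ are nonempty. Take their supersets.\smallskip

\noindent (b) The sets $W\setminus W_n$ have empty intersection, so one of them is not in $\F$. Apply (a) to the corresponding $\{W_n\}$.
\end{pf}

\section{The dichotomy for colorings}

We fix $1\leq\xi<\omega_1$, and write $\XX,\BA$ for $\XX_\xi,\BA_\xi$.

\head{(A) The example}\medskip

We build a countable tree, whose elements are called \emph{nodes}. Each node $u$ other than the root $r$ has a \emph{parent} $u^-$ and a \emph{label} $\lambda(u)<\xi$.

Each node belongs to exactly one \emph{cell}, which is an ordered pair $e=(e_0,e_1)$ of nodes. A cell of \emph{type $0$} has $e_0=e_1$ and approximates a point. A cell of \emph{type $1$} has $e_0\neq e_1$ and approximates an edge. When a cell is created, it is declared to be either \emph{initial}, or a \emph{successor} of one earlier cell of the same type. If $e'$ is reached from $e$ by finitely many successor steps, possibly none, then we write $e\sqsubseteq e'$, and also $e_i\sqsubseteq e'_i$ for each $i\in 2$.

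At stage $0$ we create the initial cell $(r,r)$, of type $0$. At stage $n+1$ we apply the following rules, once in each possible way, to the objects created at stages $\leq n$. Each application creates a new cell $e'$, made of new nodes.

\begin{itemize}
\item[(G)] \emph{Growth.} Given a cell $e$, create a successor $e'$ of $e$. Each $e'_i$ has parent $e_i$ and label $0$.

\item[(E)] \emph{Edge.} Given a cell $e$ of type $0$ and $\eta<\xi$, create an initial cell $e'$ of type $1$. Each $e'_i$ has parent $e_i$ and label $\eta$.

\item[(R)] \emph{Return.} Given a cell $e$, $i\in 2$, nodes $v\sqsubseteq w$ with $v^-=e_i$, and $\eta<\lambda(v)$, create a successor $e'$ of $e$. The node $e'_i$ has parent $w$ and label $\eta$. If $e'$ has a second node $e'_{1-i}$, then this node has parent $e_{1-i}$ and label $0$.
\end{itemize}

So (R) continues the cell $e$ after a detour through $v$ and $w$ on side $i$, at the price of a smaller label.

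\head{Notation.} Let $|e|=|e_0|=|e_1|$ be the stage at which $e$ is created, so that $|u^-|<|u|$. If $e'$ is a successor of $e$, then $e_i$ is a strict ancestor of $e'_i$ in the tree. This follows by induction on $|e'|$: in (R), $e_i$ is the parent of $v$, and $v$ is $w$ or an ancestor of $w$.\medskip

\noindent $\bullet$ A \emph{branch} is a sequence $\alpha$ of nodes with $|\alpha(0)|=0$ and $\alpha(n+1)^-=\alpha(n)$ for each $n\in\omega$. The branches form a $0$-dimensional Polish space $\XX$. The sets $N_u$ of branches through $u$ form a basis of clopen sets.\medskip

\noindent $\bullet$ A \emph{thread} is a sequence $z=(z^n)_{n\in\omega}$ of cells such that $z^0$ is initial and each $z^{n+1}$ is a successor of $z^n$. Its \emph{type} is the common type of its cells. The threads also form a Polish space $Z$. The clopen set $Z_e$ of threads through $e$ is nonempty by (G), and the sets $Z_{e'}$ with $e\sqsubseteq e'$ form a basis of $Z_e$.\medskip

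\noindent $\bullet$ Let $\pi_i(z)$ be the unique branch through all the nodes $z^n_i$, $n\in\omega$. Then $\pi_i[Z_e]\subseteq N_{e_i}$, and $\pi_i:Z\to\XX$ is continuous. Our example is the analytic relation
$$\BA:=\big\{\big(\pi_0(z),\pi_1(z)\big)\mid z\text{ is a thread of type }1\big\}.$$

\begin{defi}
A node $e_i$ \emph{forces} a set $D\subseteq\XX$ if $\pi_i^{-1}(D)$ is comeager in $Z_e$.
\end{defi}

There is no ambiguity when $e_0=e_1$, since then $\pi_0=\pi_1$ on $Z_e$. Each node $u$ forces $N_u$. If $u$ forces $D$, then so does each $v\sqsupseteq u$. By Baire's theorem, no node forces both a set and its complement.

\begin{lem}\label{untag}
Let $1\leq\eta\leq\xi$, $D\in\Sig{\eta}(\XX)$, and $v$ be a node which does not force $\XX\setminus D$. Then there are $w\sqsupseteq v$ and $\zeta<\eta$ such that each node $u$ with $u^-\sqsupseteq w$ and $\lambda(u)\geq\zeta$ forces $D$.
\end{lem}

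\begin{pf}
We use induction on $\eta$. Write $v=e_i$, so that $\pi_i^{-1}(D)$ is not meager in $Z_e$.

If $\eta=1$, then pick $z\in Z_e$ with $\pi_i(z)\in D$. For $n$ large enough, $w:=z^n_i$ satisfies $w\sqsupseteq v$ and $N_w\subseteq D$. We can take $\zeta:=0$, since $N_u\subseteq N_w$ whenever $u^-\sqsupseteq w$.

If $\eta>1$, then there are $1\leq\zeta<\eta$ and a $\Pii{\zeta}$ set $C\subseteq D$ such that $\pi_i^{-1}(C)$ is not meager in $Z_e$. By the Baire property, some $w\sqsupseteq v$ forces $C$. Let $u$ satisfy $u^-\sqsupseteq w$ and $\lambda(u)\geq\zeta$, and suppose that $u$ does not force $C$. We apply the induction hypothesis to $\XX\setminus C$ and $u$. It gives $w'\sqsupseteq u$ and $\zeta'<\zeta$ such that each node with parent $w'$ and label $\zeta'$ forces $\XX\setminus C$. As $\zeta'<\lambda(u)$, rule (R) applies to $u\sqsubseteq w'$ and $\zeta'$. It creates such a node $u'$, with $u'\sqsupseteq u^-\sqsupseteq w$. So $u'$ forces both $\XX\setminus C$ and $C$, a contradiction. Hence $u$ forces $C$, and therefore $D$.
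\end{pf}

\begin{lem}\label{nocolor}
The space $\XX$ is not a countable union of $\BA$-discrete $\Sig{\xi}$ sets.
\end{lem}

\begin{pf}
By Baire's theorem, any countable covering of $\XX$ by $\Sig{\xi}$ sets has a member $D$ such that $r$ does not force $\XX\setminus D$. Let $w\sqsupseteq r$ and $\zeta<\xi$ be given by Lemma \ref{untag}. Rule (E), applied to $(w,w)$ and $\zeta$, creates a cell $e$ of type $1$ whose two nodes force $D$. Thus $\big(\pi_0(z),\pi_1(z)\big)\in\BA\cap D^2$ for comeager many $z\in Z_e$, and $D$ is not $\BA$-discrete.
\end{pf}

\head{(B) The homomorphism}

\begin{lem}\label{hom}
Let $A$ be an analytic relation on a Polish space $X$ for which $(*)$ fails. Then there is a continuous homomorphism from $(\XX,\BA)$ into $(X,A)$.
\end{lem}

\begin{pf}
We fix complete compatible metrics on $X$ and $\omega^\omega$. As $A\neq\emptyset$, there are continuous surjections $\varphi^0:\omega^\omega\to\Delta(X)$ and $\varphi^1:\omega^\omega\to A$. Let $\G$ consist of the supersets of the sets
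$$(\varphi^0)^{-1}(X^2\setminus S),\quad\text{where }S\in\Rect\text{ is disjoint from }A.$$
No such $S=\bigcup_n C_n\times D_n$ contains $\Delta(X)$, since otherwise the sets $C_n\cap D_n$ would witness $(*)$. Thus $\G$ is a $\sigma$-filter on $\omega^\omega$.\medskip

\noindent $\bullet$ We will attach to each cell $e$ a $\sigma$-filter $\F_e$ on $\omega^\omega$ and a set $K_e\subseteq\omega^\omega$, and to each node $u$ an open set $O_u\subseteq X$.

If $u=e_i$ and $e$ has type $t$, then let $\varphi_u:\omega^\omega\to X$ be the $i$-th coordinate of $\varphi^t$. This is well defined, as the two coordinates of $\varphi^0$ agree. We call $C\subseteq X$ \emph{$u$-large} if $\varphi_u^{-1}(C)\in\F_e$. The $u$-large sets form a $\sigma$-filter on $X$. We put
$$\B^0_u:=\{O_u\},\qquad\B^\eta_u:=\{C\in\Pii{\eta}(X)\mid C\text{ is $u$-large}\}\ \text{ if }\eta\geq 1.$$
The requirements, for each cell $e$ and each node $u$ of $e$, are
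\begin{itemize}
\item[(1)] $K_e\in\F_e$, $O_u$ is $u$-large, and both sets have diameter at most $2^{-|e|}$,
\item[(2)] $\F_c\subseteq\F_e$ if $c\sqsubseteq e$,
\item[(3)] each member of $\B^{\lambda(u)}_{u^-}$ is $u$-large, if $u$ has a parent,
\item[(4)] $\G\subseteq\F_e$ if $e$ has type $0$.
\end{itemize}
Given (1), each $\B^\eta_u$ is a nonempty family of $u$-large $\Sig{\eta+1}$ sets, closed under countable intersections.\medskip

\noindent $\bullet$ We first show that these objects give the homomorphism. Pick $x_u\in O_u$ for each node $u$. By (3), $\overline{O_{u^-}}$ is $u$-large, whether or not $\lambda(u)=0$. So it meets $O_u$, and $d(x_{u^-},x_u)\leq 2^{1-|u^-|}$. As $|\alpha(n)|\geq n$, the continuous maps $\alpha\mapsto x_{\alpha(n)}$ converge uniformly to a continuous map $f:\XX\to X$.

Let $z$ be a thread of type $t$. By (1) and (2), the set
$$K_{z^0}\cap\dots\cap K_{z^n}\cap(\varphi^t)^{-1}(O_{z^n_0}\times O_{z^n_1})$$
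is in $\F_{z^n}$, so it contains a point $\gamma_n$. As $|z^n|\geq n$, the sequence $(\gamma_n)$ is Cauchy, with some limit $\gamma$. The $i$-th coordinate of $\varphi^t(\gamma_n)$ is within $2^{-n}$ of $x_{z^n_i}$, which tends to $f(\pi_i(z))$. Hence
\begin{equation}\tag{$**$}
\big(f(\pi_0(z)),f(\pi_1(z))\big)=\varphi^t(\gamma).
\end{equation}
For $t=1$ this gives $(f\times f)[\BA]\subseteq A$.\medskip

\noindent $\bullet$ It remains to construct the objects, by induction on the stage. For a new cell, it is enough to find a $\sigma$-filter satisfying (2)-(4). Indeed, these conditions persist when this $\sigma$-filter is enlarged. Since $\omega^\omega$ and $X$ have countable coverings by arbitrarily small open sets, at most three applications of Lemma \ref{filter}.(b) then give (1).

At stage $0$ we take $\G$. Now let $e'$ be created by one of the rules, whose notation we keep.\medskip

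\noindent\textbf{Case (G).} We take $\F_e$. Condition (3) holds because $O_{e_i}$ is $e_i$-large.\medskip

\noindent\textbf{Case (E).} Let $C_i\in\B^\eta_{e_i}$ for $i\in 2$. These sets are $\Sig{\xi}$ since $\eta<\xi$, and $(\varphi^0)^{-1}(C_0\times C_1)\in\F_e$. By (4), the complement of the latter set is not in $\G$, so $C_0\times C_1$ meets $A$. Thus the sets $(\varphi^1)^{-1}(C_0\times C_1)$ obtained in this way are nonempty. Their family is closed under countable intersections, so their supersets form a $\sigma$-filter. It satisfies (3), and (2) and (4) require nothing.\medskip

\noindent\textbf{Case (R).} Let $C\in\B^\eta_w$. As $\eta+1\leq\lambda(v)$, the set $X\setminus C$ is $\Pii{\lambda(v)}$. If it were $e_i$-large, then it would be $v$-large by (3), since $v^-=e_i$, and hence $w$-large by (2). This is impossible because $C$ is $w$-large. So Lemma \ref{filter}.(a) gives a $\sigma$-filter containing
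$$\F_e\cup\{\varphi_{e_i}^{-1}(C)\mid C\in\B^\eta_w\}.$$
It satisfies (2), (4), and (3) for $e'_i$. If there is a second node, then (3) holds for it as in Case (G).
\end{pf}

\begin{pf}[Proof of Theorems \ref{LZ} and \ref{main}]
Recall that (a) is equivalent to $(*)$. By Lemma \ref{hom}, (a) or (b) holds. The preimage of an $A$-discrete $\Sig{\xi}$ set under a continuous homomorphism is an $\BA$-discrete $\Sig{\xi}$ set. So (a) and (b) are incompatible, by Lemma \ref{nocolor}.
\end{pf}

\head{Remarks.} (a) By (G), each node has infinitely many children. Thus $\XX$ is homeomorphic to $\omega^\omega$.\medskip

\noindent (b) For $\xi\leq 2$, the dichotomy in [L-Z1] does not require $A$ to be analytic. We recover this by noting that if $(*)$ fails for $A$, then it fails for some countable $A'\subseteq A$. If $\xi=1$, then take $A'$ dense in $A$. If $\xi=2$, then, as in [L-Z1], remove from $X$ all the open sets covered by countably many $A$-discrete $\Sig{2}$ sets. This leaves a nonempty closed set $Y$ with no nonempty $A$-discrete relatively open subset. By Baire's theorem, any $A'$ dense in $A\cap Y^2$ works.

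\section{The dichotomy for countable unions of rectangles}

We repeat the construction of Section 3.(A), with one change: \emph{the cells of type $0$ now also have two distinct nodes}. In particular, stage $0$ creates a cell $(r_0,r_1)$ made of two roots. The three rules are the same.

Each node $e_i$ now has a well defined \emph{side} $i$. By induction on the stage, a node has the same side as its parent. So the space of branches is the disjoint union of the clopen sets $\XX^i:=N_{r_i}$, and $\pi_i$ maps $Z$ into $\XX^i$. For $t\in 2$, we define an analytic subset of $\XX^0\times\XX^1$ by
$$\BA^t:=\big\{\big(\pi_0(z),\pi_1(z)\big)\mid z\text{ is a thread of type }t\big\}.$$
Lemma \ref{untag} and its proof do not refer to the types, and remain valid word for word.\medskip

\begin{pf}[Proof of Theorem \ref{rect}]
To see that (a) and (b) are incompatible, it is enough to show that any $\Rect$ set containing $\BA^0$ meets $\BA^1$. By Baire's theorem and the Baire property, there are a rectangle $D_0\times D_1$ of the union and a cell $e$ of type $0$ such that $e_i$ forces $D_i$ for each $i\in 2$. Lemma \ref{untag}, applied to $D_0$ and $e_0$, gives a node $e'_0$ with $e'\sqsupseteq e$, and $\zeta_0<\xi$. Applied to $D_1$ and $e'_1$, it gives a node $e''_1$ with $e''\sqsupseteq e'$, and $\zeta_1<\xi$. Rule (E), applied to $e''$ and $\max(\zeta_0,\zeta_1)$, creates a cell $c$ of type $1$ such that $c_i$ forces $D_i$ for each $i\in 2$. So $D_0\times D_1$ meets $\BA^1$.\medskip

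\noindent $\bullet$ Suppose that (a) fails. Then $A_0$ and $A_1$ are nonempty, and we fix continuous surjections $\varphi^t:\omega^\omega\to A_t$. The failure of (a) also says that the supersets of the sets
$$(\varphi^0)^{-1}\big((X_0\times X_1)\setminus S\big),\quad\text{where }S\in\Rect\text{ is disjoint from }A_1,$$
form a $\sigma$-filter $\G$. We now follow the three steps of the proof of Lemma \ref{hom}, reading $A_1$ for $A$, and $X_i$ for $X$ at the nodes of side $i$. These steps used the equality of the coordinates of $\varphi^0$ only to define $\varphi_u$ when $e_0=e_1$, a case which no longer occurs. We get a continuous map $f$ whose restriction $f_i$ to $\XX^i$ takes values in $X_i$. Equality $(**)$, for both values of $t$, gives (b).\medskip

\noindent $\bullet$ Finally, (a) fails for $\Delta(2^\omega)$ and its complement, since a rectangle contained in the diagonal has at most one point. So some map sends $\BA^0$ and $\BA^1$ into disjoint sets, and they are disjoint.
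\end{pf}

\section{References}

{\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

[A]\ \ C. J. Ash, Recursive labelling systems and stability of recursive structures in hyperarithmetical degrees, \emph{Trans. Amer. Math. Soc.} 298 (1986), 497-514

[C-M-S]\ \ R. Carroy, B. D. Miller and D. T. Soukup, The open dihypergraph dichotomy and the second level of the Borel hierarchy, arXiv:1803.03205

[G-L-T-Z]\ \ N. Greenberg, D. Lecomte, D. Turetsky and M. Zelen\'y, Topology, forcing, and graph colourings, arXiv:2604.05554

[K]\ \ A. S. Kechris, \emph{Classical Descriptive Set Theory}, Springer-Verlag, 1995

[K-S-T]\ \ A. S. Kechris, S. Solecki and S. Todor\v cevi\'c, Borel chromatic numbers, \emph{Adv. Math.} 141 (1999), 1-44

[L]\ \ D. Lecomte, Forcing and colorings in a given Baire class, abstract of a talk at the Caltech Logic Seminar, June 3, 2026

[L-Z1]\ \ D. Lecomte and M. Zelen\'y, Baire-class $\xi$ colorings: the first three levels, \emph{Trans. Amer. Math. Soc.} 366 (2014), 2345-2373; arXiv:1104.4860

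[L-Z2]\ \ D. Lecomte and M. Zelen\'y, Descriptive complexity of countable unions of Borel rectangles, \emph{Topology Appl.} 166 (2014), 66-84

[Lo]\ \ A. Louveau, A separation theorem for $\Sigma^1_1$ sets, \emph{Trans. Amer. Math. Soc.} 260 (1980), 363-378

[M]\ \ B. D. Miller, The graph-theoretic approach to descriptive set theory, \emph{Bull. Symbolic Logic} 18 (2012), 554-575

[S]\ \ J. R. Steel, Forcing with tagged trees, \emph{Ann. Math. Logic} 15 (1978), 55-74

}

\end{document}
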